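\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\def\C{\mathbb C}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\ov{\overline}
\newcommand{\e}{\varepsilon}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}
\setcounter{tocdepth}{1}

\title[Equidistribution among sheets]{Quantitative equidistribution among
the sheets of a cover, and irreducibility of dynatomic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate how a Galois orbit in a fibre of a cover of the projective line
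is distributed among the sheets at infinity. This is a form of the
decomposition theorem of Sprind\v zuk and Bombieri in which the error term
depends on the radii of convergence of the individual sheets, and not on
their number. We apply it to the periodic points of $z^d+c$. For all large
$n$, the $n$-th dynatomic polynomial is irreducible for \emph{every} integer
$c$ with $|c|\ge C^n$, and its Galois group has index at most $2n$ in the
generic one. Analogous statements hold over all number fields, in terms of
the number of places at which $c$ is large. The proof combines potential
theory at all places with the arithmetic Hodge index theorem.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

In this article we prove a quantitative equidistribution theorem for Galois
orbits on covers of the projective line, uniformly in the degree of the
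cover. We use it to determine the Galois orbits of periodic points of
$z^d+c$, for periods up to a multiple of the height of $c$.

Favre and Rivera-Letelier~\cite{FRL} showed that a Galois orbit of periodic
points of a rational map is close to the equilibrium measure, with an error
controlled by the cardinality of the orbit. Their theorem does not say what
the orbits are. For a map which does not come from an algebraic group, one
expects the points of a given large period to form a single orbit; see
Morton and Patel~\cite{MP} for the beginnings of this Galois theory.

For $z^d+c$ with $c$ transcendental, this is a theorem of Bousch~\cite{Bou}
when $d=2$, and of Lau--Schleicher~\cite{LS} and Morton~\cite{Mo} in general.
For each period, Hilbert's irreducibility theorem then gives the same
conclusion for most rational $c$, without saying for which ones. For $d=2$
and the periods $5,6,7,9$, Krumm~\cite{Kr} deduced from Faltings' theorem
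that the exceptions are finite in number. The weaker problem of bounding the
number of rational periodic points has received more attention; see
Benedetto~\cite{Ben}, Doyle--Poonen~\cite{DP} and the recent work of
R.~Zhang~\cite{RZ}.

The classical effective tool for such questions is Runge's method, in the
form given to it by Sprind\v zuk~\cite{Sp}, Bombieri~\cite{Bom} and
D\`ebes~\cite{De}. In the explicit versions known to us, such as those of
Bilu--Masser~\cite{BM} and Habegger~\cite{Ha}, the constants grow like a
power of the degree of the cover. For points of period $n$ this degree is
about $d^n$, so these versions need $|c|$ to be doubly exponential in $n$.
On modular curves Bilu and Parent~\cite{BP} do much better, by means of
modular units. We shall remove the dependence on the degree without using
units.

We fall short of the expected statement in one essential respect. For a
given $c$, our results cover only finitely many periods. They say nothing
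when $c$ is fixed and $n\to\infty$, and they do not give uniform boundedness
of rational periodic points.

\subsection{Places, sheets and energies}\label{S-def}
Let $K$ be a number field and $M_K$ its set of places. The absolute value
$|\cdot|_v$ extends one of the usual absolute values of $\Q$, and
$N_v=[K_v:\Q_v]/[K:\Q]$. The Weil height is $h(t)=\sum_vN_v\log^+|t|_v$. For
each $v$ we fix an embedding of $\ov K$ in $\C_v$, the completion of an
algebraic closure of $K_v$. At finite places, analytic spaces are taken in
the sense of Berkovich.

Let $X$ be a smooth, projective, geometrically connected curve over $K$, and
$\pi:X\to\P^1$ a morphism of degree $N$. We write $\lambda$ for the
coordinate on $\P^1$. We fix $t\in K$, assume that $\pi$ is unramified above
$\infty$ and above $t$, and denote the two fibres by
$F_\infty,F_t\subset X(\ov K)$.

A \emph{disc} is a set $\{|\lambda-t|_v<r\}$ or
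$\{|\lambda|_v>R\}\cup\{\infty\}$, with $r,R\in|\C_v^*|$. A \emph{sheet} over
a disc $B$ is a connected component of $\pi^{-1}(B)$ which $\pi$ maps
isomorphically onto $B$. Equivalently, it is the image of an analytic
section of $\pi$ over $B$.

\begin{definition}\label{D-infty}
A \emph{system of radii at infinity} is a family of numbers $R_v\ge1$, almost
all equal to $1$, such that there are $N$ sheets over each disc
$U_v=\{|\lambda|_v>R_v\}\cup\{\infty\}$. At infinite places we also require
that $|t|_v\ge2R_v$ or $|t|_v\le R_v-1$. The \emph{energy} of the system is
$E_\infty=\sum_vN_v\log R_v$.
\end{definition}

The last requirement can be met by tripling $R_v$ where it fails. Given such
a system, we put
\[
S=\{v\in M_K\,;\ |t|_v>R_v\},\qquad
\ell_v=N_v\log\frac{|t|_v}{R_v}\quad(v\in S),\qquad
L=\sum_{v\in S}\ell_v .
\]
Comparing term by term, we get
\begin{equation}\label{e-L}
h(t)-E_\infty\le L\le h(t).
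\end{equation}
For $v\in S$, following the sheets over $U_v$ defines a bijection
$\iota_v:F_t\to F_\infty$.

\begin{definition}\label{D-t}
The fibre $F_t$ has \emph{energy at most $E_t$} if the following holds for
each $x\in F_t$. There are a number field $K'\supset K$ over which $x$ is
rational and, for the places $w$ of $K'$ not above $S$, radii
$0<r_w(x)\le1$, almost all equal to $1$, such that $x$ lies on a sheet over
$\{|\lambda-t|_w<r_w(x)\}$ and
\[
\sum_{w\nmid S}N_w\log r_w(x)^{-1}\le E_t .
\]
\end{definition}

It is essential that $r_w(x)$ may depend on $x$. A branch point near $t$
then affects only the few sheets which are ramified there. In our
applications $\pi$ has exponentially many branch points, while $E_t$ is only
of order $h(t)\log N$.

\subsection{Main results}
We give both fibres the uniform probability measure, and write
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the corresponding inner
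product and norm. The \emph{density} of a subset is its measure. The word
\emph{invariant} refers to $\Gal(\ov K/K)$.

\begin{theorem}\label{T-main}
For all invariant functions $\varphi:F_t\to\R$ and $\psi:F_\infty\to\R$ of
mean zero,
\[
\Big|\sum_{v\in S}\ell_v\,\langle\varphi,\psi\circ\iota_v\rangle\Big|
\le\sqrt{E_\infty E_t}\ \|\varphi\|\,\|\psi\| .
\]
\end{theorem}

Take for $\varphi$ the centred indicator function of a Galois orbit $W$. The
theorem then says that the sets $\iota_v(W)$, weighted by the $\ell_v$, are
equidistributed in $F_\infty$ with respect to invariant test functions. The
total weight is about $h(t)$ and, for a fixed cover, the error is of order
$\sqrt{h(t)}$. This is the shape of the theorem of Sprind\v zuk and Bombieri.
The point here is that $N$ does not occur.

When the points at infinity are rational, every test function is allowed,
and we obtain lower bounds for the size of orbits.

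\begin{theorem}\label{T-density}
Assume that all points of $F_\infty$ are $K$-rational. Then the density
$\delta$ of every non-empty invariant subset of $F_t$ satisfies
\[
\delta L^2\ge\sum_{v\in S}\ell_v^2-E_\infty E_t,
\qquad\text{and}\qquad
\delta L\ge\ell_v-\sqrt{E_\infty E_t}\quad\text{for all }v\in S .
\]
\end{theorem}

\subsection{Dynamical applications}
Fix $d\ge2$ and let $f_c(z)=z^d+c$. The $n$-th \emph{dynatomic polynomial} is
\[
\Phi_n(z,c)=\prod_{m\mid n}\big(f_c^m(z)-z\big)^{\mu(n/m)}\in\Z[z,c].
\]
Its degree in $z$ is $nr$, where $r=r(n)$ is the number of cycles of length
$n$ for generic $c$. We have $r\ge d^n/(2n)$ for $n\ge4$. When $f_c^n(z)-z$
has simple roots, the roots of $\Phi_n(z,c)$ are the points of exact period
$n$. The Galois group is then contained in the group
\[
\Gamma_n=(\Z/n\Z)^r\rtimes\mathfrak S_r
\]
of permutations of these points which commute with $f_c$.

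\begin{theorem}\label{T-dyn}
There is an effective constant $C=C(d)$ with the following property. Let $K$
be a number field, let $c\in K$, and let $s\ge1$ be an integer such that
$|c|_v>1$ for at most $s$ places of $K$, finite or infinite. If
\[
C\log(2s)\le n\le\frac{h(c)}{C\,s\log(2s)},
\]
then $\Phi_n(z,c)$ is irreducible over $K$, and its Galois group has index at
most $2n$ in $\Gamma_n$.
\end{theorem}

For $c\in\Z$ one can take $s=1$, so the exceptional integers are bounded by a
fixed power of the degree of $\Phi_n$. In the quadratic case we can be
precise about the small periods.

\begin{corollary}\label{C-int}
There is an effective absolute constant $C$ such that the $n$-th dynatomic
polynomial of $z^2+c$ is irreducible over $\Q$ for every $n\ge7$ and every
integer $c$ with $|c|\ge C^n$.
\end{corollary}

The number of places plays no role if one of them carries a definite part of
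the height.

\begin{theorem}\label{T-place}
For $0<\theta\le1$ there is an effective constant $C=C(d,\theta)$ such that
the conclusions of Theorem~\ref{T-dyn} hold whenever $C\le n\le h(c)/C$ and
$N_v\log|c|_v\ge\theta\,h(c)$ for some place $v$ of $K$.
\end{theorem}

This applies to every reduced fraction $a/b$ such that $b$ is divisible by a
prime power at least $\max\{|a|,|b|\}^\theta$.

\subsection{Strategy of the proof}
In~\cite{FRL}, one spreads out the points of a Galois orbit, uses the
positivity of the energy of measures of total mass zero, and sums over all
places. We follow the same pattern on $X$. Each point of the two fibres is
spread over the boundary of a sheet containing it. These sheets are equal or
disjoint, so all the mutual energies can be computed exactly. The global
positivity is provided by the arithmetic Hodge index theorem, and
Theorem~\ref{T-main} is the resulting Cauchy--Schwarz inequality.

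Both ingredients are known. The square root in the decomposition theorem goes
back to N\'eron's theory of quadratic heights, see~\cite{Bom}. The use of
equilibrium Green functions in the Hodge index theorem is due to
Bost~\cite{Bost}, and to Bost and Chambert-Loir~\cite{BCL} at finite places.
What we add is the sheet-by-sheet accounting, and its use on fibre powers of
dynatomic curves.

For periodic points, the radius of a sheet is controlled by the multiplier
of the one cycle concerned. The product formula then bounds the energy
linearly in $n$. Theorem~\ref{T-density} shows that every Galois orbit has
density at least a constant times $1/s$, which is not yet irreducibility. We
therefore apply it to $k$-tuples of periodic points, with $k$ of order
$\log(2s)$. This raises the degree to about $d^{kn}$, but only multiplies the
energy by $k$. An orbit of density at most $1/2$ would give an orbit of tuples
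of density at most $2^{-k}$, which is too small.

\subsection{Plan of the article}
Section~\ref{S-local} contains the local potential theory.
Theorems~\ref{T-main} and~\ref{T-density} are proved in
Section~\ref{S-global}. In Section~\ref{S-dynatomic} we estimate the energies
of dynatomic curves. The dynamical statements are proved in
Section~\ref{S-galois}, which ends with some examples.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Potential theory on a sheet}\label{S-local}

In this section we work at a fixed place, which we omit from the notation.

\subsection{Green functions of discs}\label{S-green}
We use the local parameter $\tau=\lambda-t$ at $t$, and $\tau=1/\lambda$ at
$\infty$. The Green function $g$ of a disc $B$, with pole at one of these
points, is extended by $0$ outside $B$. Its \emph{conformal radius} $\rho$ is
defined by $g=-\log|\tau|+\log\rho+o(1)$ at the pole. We need three cases.
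\begin{enumerate}
\item[(a)] $B=\{|\lambda-t|<r\}$, with pole $t$. Then
$g=\log^+(r/|\lambda-t|)$ and $\rho=r$.
\item[(b)] $B=\{|\lambda|>R\}\cup\{\infty\}$, with pole $\infty$. Then
$g=\log^+(|\lambda|/R)$ and $\rho=1/R$.
\item[(c)] The same disc, with pole $t\in B$. On $B$ we have
\[
g=\log\frac{|\bar t\lambda-R^2|}{R\,|\lambda-t|}
\qquad\text{or}\qquad
g=\log\frac{|t|\,|\lambda|}{R\,|\lambda-t|},
\]
according as the place is infinite or finite. Hence $\rho=(|t|^2-R^2)/R$ or
$\rho=|t|^2/R$.
\end{enumerate}
When $|t|>R$, the value of (b) at $t$ and the value of (c) at $\infty$ are
both $\log(|t|/R)$. Under the conditions of Definition~\ref{D-infty}, we have
$\rho\ge1$ in case (c).

\subsection{Lifting to the cover}
Let $V$ be a sheet over $B$, and $x\in V$ the point above the pole. Define
$g_x=g\circ\pi$ on $V$, and $g_x=0$ elsewhere on $X$. We metrize $\cO_X(x)$ by
giving its canonical section the norm $e^{-g_x}$.

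\begin{lemma}\label{L-metric}
This metric is continuous and semipositive. Its curvature is a probability
measure $\mu_x$ carried by the boundary of $V$.
\end{lemma}

\begin{proof}
Since $V$ is closed in $\pi^{-1}(B)$, its boundary lies above that of $B$. So
$g_x$ is continuous away from $x$. Near $x$, the function
$g_x+\log|\tau\circ\pi|$ is continuous, and $\tau\circ\pi$ is a local
parameter.

At an infinite place, $g_x$ is non-negative, harmonic on $V\setminus\{x\}$ and
zero outside $V$. It is therefore subharmonic on $X\setminus\{x\}$, and
harmonic there off $\partial V$. The curvature is thus a positive measure on
$\partial V$, of mass $\deg\cO_X(x)=1$.

At a finite place, $V$ is an open disc. Its boundary is a single point $\xi$,
which is of type~2 because the radius of $B$ lies in the value group. The
function $g_x$ is locally constant off the segment $[\xi,x]$, and on that
segment it is the distance to $\xi$. It therefore comes from a semistable
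model having $\xi$ as a vertex, and the curvature is the Dirac mass at $\xi$;
see~\cite{Th}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equidistribution among the sheets}\label{S-global}

\subsection{Generalities}
We use two standard facts on a smooth projective geometrically connected
curve over a number field $K'$. Intersection numbers are normalized by the
weights $N_w$.

First, let $\bar x$ and $\bar x'$ be the bundles attached to two rational
points, with semipositive adelic metrics. Write $g_{x,w}$ and $g_{x',w}$ for
their Green functions, $\mu_{x,w}$ for the curvatures of $\bar x$, and
$h_{\bar x}$ for its height function. Then, by~\cite{CLT},
\begin{equation}\label{e-int}
\bar x\cdot\bar x'=h_{\bar x}(x')+\sum_wN_w\int g_{x',w}\,d\mu_{x,w}.
\end{equation}

Second, a difference $\ov D$ of semipositive adelic $\Q$-line bundles whose
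degree is zero satisfies $\ov D^{\,2}\le0$. This is the Hodge index theorem of
Faltings~\cite{Fa} and Hriljac~\cite{Hr}; see~\cite{YZ} for adelic metrics.

\subsection{Positivity}
Choose $K'$ so that all points of $F=F_\infty\cup F_t$ are rational and all
the radii of Definition~\ref{D-t} are defined over it. Enlarging the field
does not change the energies. Let $w$ be a place of $K'$ above $v$. We attach
to each $x\in F$ the sheet $V_{x,w}$ through $x$ which lies
\begin{itemize}
\item over $U_v$, if $x\in F_\infty$ or $v\in S$;
\item over $\{|\lambda-t|_w<r_w(x)\}$, if $x\in F_t$ and $v\notin S$.
\end{itemize}
Let $g_{x,w}$ and $\rho_{x,w}$ be the Green function and the conformal radius
given by Section~\ref{S-local}.

\begin{proposition}\label{P-pos}
For all real numbers $(a_x)_{x\in F}$ with sum zero,
\[
\sum_wN_w\Big(\sum_xa_x^2\log\rho_{x,w}
+\sum_{x\ne x'}a_xa_{x'}\,g_{x,w}(x')\Big)\le0 .
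\]
\end{proposition}

The proof relies on the following observation.

\begin{lemma}\label{L-disjoint}
Let $x\ne x'$ be points of $F$. The sheets $V_{x,w}$ and $V_{x',w}$ are
disjoint, except when $v\in S$ and the two points lie on the same sheet over
$U_v$. In that case they are equal.
\end{lemma}

\begin{proof}
Two sheets over the same disc are equal or disjoint, and a sheet contains at
most one point of each fibre. This settles the case $v\in S$, and the case of
two points of $F_\infty$.

Let $v\notin S$. Since $r_w(x)\le1$, the discs centred at $t$ do not meet
$U_v$. It remains to consider two points of $F_t$. If their sheets met, then
by connectedness the sheet over the smaller disc would lie in the other. The
latter would contain two points of $F_t$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-pos}]
For almost all $w$, the curve has good reduction, $\pi$ is \'etale at the
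reduction of $x$, and the disc below $V_{x,w}$ is a residue disc. Then
$V_{x,w}$ is the residue disc of $x$, and $g_{x,w}$ is the Green function given
by a fixed model. By Lemma~\ref{L-metric}, the $g_{x,w}$ define a semipositive
adelic metric on $\cO_X(x)$. Call the result $\bar x$.

The sheets are open, and pairwise equal or disjoint. So none of them meets
$\partial V_{x,w}$, and every $g_{x',w}$ vanishes on the support of
$\mu_{x,w}$. Formula~\eqref{e-int} reduces to
$\bar x\cdot\bar x'=h_{\bar x}(x')$.

For $x'\ne x$ we compute this height with the canonical section, and find
$\sum_wN_wg_{x,w}(x')$. For $x'=x$ we divide the canonical section by
$\tau\circ\pi$, and find $\sum_wN_w\log\rho_{x,w}$. The expression in the
statement is therefore $(\sum a_x\bar x)^2$. It is non-positive for rational
$a_x$ by the Hodge index theorem, and for real $a_x$ by continuity.
\end{proof}

\subsection{Proof of Theorem~\ref{T-main}}
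Let $\alpha,\beta\in\R$. We apply Proposition~\ref{P-pos} with
$a=\alpha\varphi$ on $F_t$ and $a=\beta\psi$ on $F_\infty$, and evaluate the
terms by \S\ref{S-green}.

The diagonal terms over $\infty$ add up to $-N\beta^2E_\infty\|\psi\|^2$. Those
over $t$ add up to at least $-N\alpha^2E_t\|\varphi\|^2$, because
$\rho_{x,w}\ge1$ above $S$.

By Lemma~\ref{L-disjoint}, the other terms vanish unless $w$ lies above some
$v\in S$. The matching of the two fibres at such a $w$ is conjugate to
$\iota_v$ by an element of $\Gal(\ov K/K)$. As $\varphi$ and $\psi$ are
invariant and $\sum_{w\mid v}N_w=N_v$, the places above $v$ contribute
$2N\alpha\beta\,\ell_v\langle\varphi,\psi\circ\iota_v\rangle$.

Dividing by $N$, we obtain
\[
2\alpha\beta\sum_{v\in S}\ell_v\langle\varphi,\psi\circ\iota_v\rangle
\le\alpha^2E_t\|\varphi\|^2+\beta^2E_\infty\|\psi\|^2 .
\]
This holds for all $\alpha$ and $\beta$, which proves the theorem. \qed

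\subsection{Proof of Theorem~\ref{T-density}}
Let $W\subset F_t$ be invariant of density $\delta>0$. Put
$\varphi=\mathbf 1_W-\delta$ and $W_v=\iota_v(W)$, so that
$\|\varphi\|^2\le\delta$. Every function on $F_\infty$ is invariant.

First take $\psi=\sum_v\ell_v(\mathbf 1_{W_v}-\delta)$. The left side in
Theorem~\ref{T-main} is $\|\psi\|^2$, so $\|\psi\|^2\le E_\infty E_t\,\delta$.
On the other hand,
\[
\|\psi\|^2=\Big\|\sum_v\ell_v\mathbf 1_{W_v}\Big\|^2-\delta^2L^2
\ge\delta\sum_v\ell_v^2-\delta^2L^2 .
\]
This gives the first inequality.

Next take $\psi=\mathbf 1_{W_v}-\delta$ for one place $v$. The left side in
Theorem~\ref{T-main} is at least $\ell_v\delta-L\delta^2$, and the right side
is at most $\sqrt{E_\infty E_t}\,\delta$. This gives the second. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Energy of dynatomic curves}\label{S-dynatomic}

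In this section $K$ contains the group $\mu_d$ of $d$-th roots of unity, and
we use the family $f(z)=z^d-\lambda^d$. The constants $C_1,C_2,\dots$ are
effective and depend only on $d$.

For $t\in K$ and $1\le k\le r$, let $\Omega_k$ be the set of $k$-tuples of
points of exact period $n$ of $z^d-t^d$ which lie in distinct cycles. Our goal
is the following statement.

\begin{proposition}\label{P-orbits}
There is a constant $C_1$ with the following properties.
\begin{enumerate}
\item If $|t|_v>1$ for at most $s$ places, where $s\ge1$, and
$h(t)\ge C_1skn$, then every Galois orbit in $\Omega_k$ has density at least
$1/(2s)$.
\item If $N_v\log|t|_v\ge\theta h(t)$ for some place, where $0<\theta\le1$, and
$h(t)\ge C_1\theta^{-2}kn$, then every Galois orbit in $\Omega_k$ has density
at least $\theta/2$.
\end{enumerate}
In both cases the equation for the points of period dividing $n$ has simple
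roots.
\end{proposition}

\subsection{The curves}
Let $P(\lambda,z)=f^n(z)-z$. It has integer coefficients and is monic of degree
$d^n$ in $z$. For $\lambda\ne0$, put $y_i=f^i(z)/\lambda$ and
$u=\lambda^{1-d}$. The equation $P=0$ becomes
\begin{equation}\label{e-y}
y_i^d=1+u\,y_{i+1},\qquad i\in\Z/n\Z .
\end{equation}
This system is finite and free of rank $d^n$ over the line with coordinate
$1/\lambda$, a basis being the monomials with all exponents less than $d$. The
two descriptions glue to a finite flat scheme $\cP\to\P^1$.

Over the open set where $\cP$ is \'etale, the $k$-tuples of points of exact
period $n$ in distinct cycles form a union of components of the $k$-th fibre
power of $\cP$. We let $X$ be the normalization of its closure.

By~\cite{Bou,LS,Mo}, the Galois group of $\Phi_n$ over $\C(c)$ is the whole of
$\Gamma_n$. The splitting field is unramified at $c=0$, because $z^{d^n}-z$ has
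simple roots. The extension $\C(\lambda)/\C(c)$ given by $c=-\lambda^d$ is
totally ramified there. The Galois group over $\C(\lambda)$ is therefore still
$\Gamma_n$, and $X$ is geometrically connected.

\subsection{Sheets at infinity}
At finite places put $R_v=|d|_v^{-2}$. At infinite places put $R_v=4$ if
$|t|_v\ge8$, and $R_v=9$ otherwise.

\begin{lemma}\label{L-cusp}
The scheme $\cP$ has $d^n$ disjoint sections over each $U_v$. On them,
$|y_i|_v\le1$ if $v$ is finite and $|y_i|_v\le2$ if $v$ is infinite. The $R_v$
form a system of radii at infinity for $X$, with $E_\infty\le2\log(3d)$, and all
points of $F_\infty$ are $K$-rational.
\end{lemma}

\begin{proof}
Let $b(x)=(1+x)^{1/d}$ be the binomial series, and let
$\omega=(\omega_i)\in\mu_d^{\Z/n\Z}$. Start from $Y_i=\omega_i$ and iterate the
substitution $Y_i\mapsto\omega_i\,b(uY_{i+1})$. The iterates converge
$u$-adically to a solution of~\eqref{e-y} in $K[[u]]$, with constant terms
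$\omega_i$.

The series $((1+dy)^d-1)/d^2$ lies in $y+y^2\Z[y]$. Inverting it gives
$b(d^2x)\in1+dx\Z[[x]]$. Hence $Y_i-\omega_i\in d\,u'\,\Z[\mu_d][[u']]$, where
$u'=u/d^2$. At a finite place we have $|u'|_v<1$ on $U_v$. So $Y_i$ converges
there, and $|Y_i-\omega_i|_v<|d|_v$. Distinct elements of $\mu_d$ are at
distance at least $|d|_v$, since $\prod_{\zeta\ne1}(1-\zeta)=d$. Thus the value
of $Y_i$ determines $\omega_i$.

At an infinite place we have $|u|<1/4$ on $U_v$. By induction, all the iterates
are holomorphic and bounded by $2$ for $|u|<1/4$. The same is then true of
$Y_i$. The argument of $Y_i/\omega_i=b(uY_{i+1})$ is less than $\pi/(2d)$ in
absolute value, so again $Y_i$ determines $\omega_i$.

We have found $d^n$ disjoint sections, so $\cP$ is \'etale and trivial over
$U_v$. The same holds for $X$, whose points at infinity are tuples of words
$\omega$. Finally $E_\infty\le2\log d+\log9$.
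\end{proof}

From now on we assume $S\ne\emptyset$. By the lemma, $P(t,z)$ then has simple
roots. So $\pi$ is unramified above $t$, and $F_t=\Omega_k$.

\subsection{Radius of a sheet}

\begin{lemma}\label{L-implicit}
Let $w$ be a place and $z_0\in\C_w$ a root of $P(t,z)$, with
$a=\partial_zP(t,z_0)\ne0$. Suppose that $|P|_w\le1$ on the closed bidisc with
centre $(t,z_0)$ and radius $\e\in|\C_w^*|$, $\e\le1$. Put $\kappa_w=1$ if $w$ is
finite and $\kappa_w=1/12$ otherwise. Then $\kappa_w|a|_w^2\e^3\le1$, and $z_0$
extends to an analytic family of simple roots of $P$ over the disc
\[
|\lambda-t|_w<\kappa_w|a|_w^2\,\e^3 .
\]
\end{lemma}

\begin{proof}
Rescale the bidisc to the unit bidisc. We get a polynomial $Q(x,y)$ bounded by
$1$, with $Q(0,0)=0$. The number $e=\partial_yQ(0,0)$ satisfies
$|e|=|a|\e\le1$. It suffices to solve $Q=0$ for $|x|<\kappa_w|e|^2$.

If $w$ is finite, the polynomial $e^{-2}Q(e^2x,ey)$ has integral coefficients,
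no constant term, and its coefficient of $y$ is $1$. It has a root $y(x)$ which
is a power series with integral coefficients and no constant term. This series
converges for $|x|<1$, and the derivative in $y$ is a unit along it.

If $w$ is infinite, let $|y|=|e|/4$ and $|x|<|e|^2/12$. Cauchy's estimates and
Schwarz's lemma give
\[
|Q(0,y)-ey|\le\frac{|y|^2}{1-|y|}\le\frac{|e|^2}{12},\qquad
|Q(x,y)-Q(0,y)|\le2|x|<\frac{|e|^2}{6}.
\]
Hence $|Q(x,y)-ey|<|ey|$. By Rouch\'e's theorem, $Q(x,\cdot)$ has exactly one
root in $|y|<|e|/4$. It is simple, and depends holomorphically on $x$.
\end{proof}

\begin{lemma}\label{L-energy}
The fibre $F_t$ has energy at most $E_t=C_2\,kn\,(h(t)+1)$.
\end{lemma}

\begin{proof}
Let $z_0$ be a point of period $n$, with orbit $(z_i)$, in a number field
$K'\supset K$. Then
\[
a=\partial_zP(t,z_0)=\prod_{i=0}^{n-1}d\,z_i^{d-1}-1\ne0 .
\]
Let $w$ be a place of $K'$ above $v\notin S$, so that $|t|_w\le R_v$. We look
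for a radius $\e_w$ as in Lemma~\ref{L-implicit}.

If $w$ is finite and does not divide $d$, then $t$ and $z_0$ are integral, and
we take $\e_w=1$.

Otherwise, all the $z_i$ satisfy $|z_i|_w\le2R_v$, because larger points escape
to infinity. On the bidisc of radius $3R_v$ about the origin, $z^d-\lambda^d$ is
Lipschitz for the maximum norm, with a constant $A\ge1$ depending only on $d$.
If $t$ and $z_0$ are moved by at most $(2A)^{-n}$, then by induction $z_i$ moves
by at most $A^i(2A)^{-n}\le1/2$, for $i\le n$. So $|P|_w\le1$ on this bidisc. We
take for $\e_w$ any element of the value group between $(3A)^{-n}$ and
$(2A)^{-n}$.

Put $r_w(z_0)=\kappa_w|a|_w^2\e_w^3$. The places which are infinite or divide $d$
have total weight at most $d$. Using the product formula, we get
\[
\sum_{w\nmid S}N_w\log r_w(z_0)^{-1}
\le-2\sum_{w\nmid S}N_w\log|a|_w+C_3n
=2\sum_{w\mid S}N_w\log|a|_w+C_3n .
\]
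Above $S$, Lemma~\ref{L-cusp} gives $|a|_w\le|t|_w^{(d-1)n}$ at finite places,
and $|a|_w\le2d^n(2|t|_w)^{(d-1)n}$ at infinite places. The last sum is
therefore at most $2(d-1)n\,h(t)+C_4n$.

For $x\in F_t$, let $r_w(x)$ be the product of the radii of its $k$
coordinates. It is at most each of them. Over the disc of this radius, the $k$
families of roots give a section of the fibre power of $\cP$. This section lies
in the \'etale locus, so it is a section of $X$ through $x$. Adding the $k$
estimates finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{P-orbits}}
Write $h=h(t)$. If $C_1$ is large, then \eqref{e-L} gives $h/2\le L\le h$, and in
particular $S\ne\emptyset$. Lemmas~\ref{L-cusp} and~\ref{L-energy} give
$E_\infty E_t\le C_5knh$. Let $\delta$ be the density of an orbit.

In the first case $|S|\le s$, so $\sum\ell_v^2\ge L^2/s$.
Theorem~\ref{T-density} yields
\[
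\delta\ge\frac1s-\frac{4C_5kn}{h}\ge\frac1{2s}.
\]
In the second case $N_v\log(|t|_v/R_v)\ge\theta h-E_\infty>0$, so $v\in S$.
Theorem~\ref{T-density} yields
\[
\delta h\ge\delta L\ge\theta h-E_\infty-\sqrt{C_5knh}\ge\theta h/2 .
\]
The last step in each display holds once $C_1$ is large enough. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Galois groups of periodic points}\label{S-galois}

In the next two paragraphs $G$ is any subgroup of $\Gamma_n$. It acts on the
sets $\Omega_k$, and we let $\Omega_0$ be a point.

\subsection{From large orbits to transitivity}

\begin{lemma}\label{L-trans}
Let $j,m\ge1$ be integers and $q\ge1$ a real number, with $2^m>q$ and
$r\ge qm+j-1$. If every orbit of $G$ in $\Omega_{m+j-1}$ has density at least
$1/q$, then $G$ is transitive on $\Omega_j$.
\end{lemma}

\begin{proof}
The projections between the $\Omega_i$ have fibres of constant size. So the
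hypothesis holds for all $\Omega_i$ with $i\le m+j-1$.

Suppose the conclusion fails, and let $i\le j$ be minimal such that $G$ is not
transitive on $\Omega_i$. Choose an orbit $O\subset\Omega_i$ of density
$\delta\le1/2$. For $x\in\Omega_{i-1}$ put $A_x=\{a\,;\ (x,a)\in O\}$. There are
$r'=r-i+1\ge qm$ cycles not met by $x$. Let $p_1,\dots,p_{r'}$ be the
proportions of these cycles which lie in $A_x$. Since $G$ is transitive on
$\Omega_{i-1}$, the mean of the $p_l$ is $\delta$, for every $x$. As
$\delta\ge1/q$, at least $m$ of them are non-zero.

Consider the tuples $(x,a_1,\dots,a_m)\in\Omega_{i-1+m}$ with all $a_l$ in $A_x$.
They form a non-empty $G$-invariant set. Its density is the $m$-th elementary
symmetric function of the $p_l$, divided by $\binom{r'}{m}$. By Maclaurin's
inequality this is at most $\delta^m\le2^{-m}<1/q$, a contradiction.
\end{proof}

\subsection{The index}
The next lemma uses a consequence of the classification of finite simple
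groups: a $6$-transitive finite permutation group contains the alternating
group~\cite{Ca}. Our irreducibility statements do not depend on it.

\begin{lemma}\label{L-index}
If $r\ge8$ and $G$ is transitive on $\Omega_6$, then $[\Gamma_n:G]\le2n$.
\end{lemma}

\begin{proof}
The image of $G$ in $\mathfrak S_r$ contains $\mathfrak A_r$. So the subgroup
$M=G\cap(\Z/n\Z)^r$ is stable under $\mathfrak A_r$. It suffices to show that
$M$ contains all the differences $e_i-e_j$ of basis vectors, for then
$|G|\ge n^{r-1}r!/2$.

Let $p$ be a prime dividing $n$, and let $H\subset G$ be the subgroup preserving
each of the first three cycles. Since $G$ is transitive on $\Omega_3$, the
rotations of these cycles give a surjection $H\to\F_p^3$. If every element of
$M$ were constant modulo $p$, then $H/M$ would map onto the quotient of $\F_p^3$
by the diagonal. This is impossible, because $H/M$ is $\mathfrak A_{r-3}$ or
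$\mathfrak S_{r-3}$.

So there are $a\in M$ and a $3$-cycle $\gamma$ such that $b=(1-\gamma)a$ has a
coordinate $b_i$ prime to $p$. The vector $b$ is supported on the three indices
moved by $\gamma$. For $j,l$ outside these indices,
\[
\big(1-(i\ j\ l)\big)\,b=b_i(e_i-e_j)\in M .
\]
By double transitivity, the ideal of those $\beta\in\Z/n\Z$ with
$\beta(e_i-e_j)\in M$ does not depend on $i\ne j$. We have shown that it lies in
no maximal ideal, so it contains $1$.
\end{proof}

\subsection{Proofs of the dynamical statements}
Choose $t$ with $t^d=-c$, and put $K'=K(t,\mu_d)$. Then $[K':K]\le d^2$ and
$h(t)=h(c)/d$. The Galois group $G$ of $\Phi_n(z,c)$ over $K'$ is a subgroup of
the Galois group over $K$, so it is enough to study $G$.

\begin{proof}[Proof of Theorem~\ref{T-dyn}]
At most $d^2s$ places of $K'$ satisfy $|t|_w>1$. Put
\[
q=2d^2s,\qquad m=\lfloor\log_2q\rfloor+1,\qquad k=m+5 .
\]
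Let $C$ be large. The lower bound on $n$ gives $r\ge d^n/(2n)\ge qm+5$, and the
upper bound gives $h(t)\ge C_1d^2skn$. By Proposition~\ref{P-orbits}, every orbit
of $G$ in $\Omega_k$ has density at least $1/q$. By Lemma~\ref{L-trans}, $G$ is
transitive on $\Omega_6$. In particular it is transitive on $\Omega_1$, which is
irreducibility. The bound on the index is Lemma~\ref{L-index}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-place}]
Some place $w$ of $K'$ above $v$ has $N_w\ge N_v/d^2$. It satisfies
$N_w\log|t|_w\ge\theta d^{-2}h(t)$. We repeat the preceding proof with
$q=2d^2/\theta$, using the second case of Proposition~\ref{P-orbits}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C-int}]
Here $K'=\Q(\sqrt{-c})$, and $|t|_w>1$ for at most two places. If $|c|\ge C^n$ with
$C$ large, Proposition~\ref{P-orbits} shows that every orbit in $\Omega_3$ has
density at least $1/4$. We have $r(7)=18$, and $r(n)\ge2^n/(2n)\ge16$ for $n\ge8$.
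So Lemma~\ref{L-trans} applies with $q=4$, $m=3$ and $j=1$.
\end{proof}

\subsection{Examples}
We end by showing that three features of our statements cannot be removed.

The rationality of $F_\infty$ is needed in Theorem~\ref{T-density}. Consider the
double cover $\lambda=(y^2+2)/(y^2-2)$ over $\Q$, whose points at infinity are
conjugate. If $a^2-2b^2=1$, the fibre over the integer $t=a^2+2b^2$ consists of
the rational points $\pm a/b$. For large $t$, the set $S$ has one element and
$E_\infty E_t=O(h(t))$. The conclusion of the theorem would force
$\delta\to1$, whereas $\delta=1/2$.

With two places, that theorem cannot give irreducibility by itself. The cover
$\lambda=y+1/y$ has rational points at infinity. Take $y=2^a/3^b$, with $a,b$ large
and $y$ close to $1$. Then $S=\{2,3\}$, the two weights are nearly equal, and
$\delta=1/2$. The first inequality of the theorem is asymptotically an equality.
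This is why we had to pass to tuples.

Finally, some lower bound on the period is needed in Corollary~\ref{C-int}. The
sums of the points of the two cycles of length $3$ of $z^2+c$ are the roots of
$\sigma^2+\sigma+c+2$. For every integer $\sigma$, these sums are distinct integers
when $c=-(\sigma^2+\sigma+2)$. The polynomial $\Phi_3(z,c)$ is then a product of two
cubics over $\Q$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
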